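\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P^1}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathcal H}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\SL}{\mathrm{SL}_2}

\begin{document}
\title[Lifting motivic local systems to algebraic solutions]{Lifting motivic local systems from characteristic $p$ to algebraic solutions of Painlev\'e VI and Schlesinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

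\begin{abstract}
We prove that a tame abelian scheme with real multiplication and a cusp on the generic punctured line in characteristic $p$ lifts, up to isogeny, to characteristic zero. The prime $p$, the number of punctures and the remaining local monodromy are arbitrary. Hence, once the trace field is fixed, on all but finitely many four-punctured lines over finite fields every tame rank-2 local system with a cusp comes from an algebraic solution of Painlev\'e VI. In any rank, arithmetic local systems on the generic line have finite braid orbit when $p$ is large relative to the rank and the trace field. Finally, in every characteristic we construct a tame abelian scheme on the generic four-punctured line whose local system has infinite braid orbit.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $k$ be an algebraically closed field, let $D\subset\PP_k$ consist of $n\geq4$ points, and put $U=\PP\setminus D$. Let $K$ be a totally real field. An abelian scheme $\pi\colon A\to U$ has \emph{real multiplication by $K$} if $\OO_K$ acts on it and its relative dimension is $[K:\Q]$. For a prime $\ell$ invertible in $k$ there is then a decomposition
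\[R^1\pi_*\Qb_\ell=\bigoplus_{\sigma\colon K\to\Qb_\ell}\LL_\sigma\]
into rank-2 \emph{eigen local systems}. We call a puncture a \emph{cusp} of a local system if the local monodromy there is infinite. The cusps of $A$ are the punctures of potentially multiplicative reduction.

If $k=\mathbb C$ and $D$ is very general, each $\LL_\sigma$ has finite orbit under the braid group $\pi_1(M_{0,n}(\mathbb C))$. Finite orbits are the monodromy data of algebraic solutions of the Schlesinger equations, and of Painlev\'e VI when $n=4$ and the rank is $2$. In rank $2$ they have been classified; see Lisovyy--Tykhyy \cite{LT}, Lam--Landesman--Litt \cite{LLL} and Bronstein--Maret \cite{BM}.

Yang and Zuo \cite{YZ} found a way to obtain algebraic solutions from characteristic $p$. They realize rank-2 local systems over finite fields by abelian schemes, using Drinfeld's theorem, and lift those schemes to characteristic zero. Their argument concerns four punctures, one type of local monodromy and a supersingular prime. Lam and Litt \cite{LL} recovered the same solutions by middle convolution. They also observed that at ordinary primes the trace fields can ramify at $p$, a case outside the lifting argument of \cite{YZ}. In this note we ask how general this passage from characteristic $p$ to algebraic solutions is.

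Regard $M=M_{0,n}$ as a scheme over $\mathbb Z$, and write $U_T$ for the punctured line over an $M$-scheme $T$. Let $s$ be a geometric point of $M$ of characteristic $p$, with strict henselization $M_{(s)}$. A tame $\Qb_\ell$-local system $\LL$ on $U_s$ extends uniquely over $M_{(s)}$ \cite[XIII]{SGA}. Its fibre at a geometric point of $M_{(s)}$ of characteristic zero is a \emph{lift} of $\LL$. We call a semisimple $\LL$ \emph{braid-finite} if a lift has finite orbit under the braid group, or equivalently under its completion $\pi_1(M_{\Qb})$. The scheme $M_{(s)}\otimes\Q$ is connected, and $\pi_1(M_{\Qb})$ is normal in $\pi_1(M_\Q)$. So this property is independent of the lift and is constant in connected tame families.

The \emph{generic line} in characteristic $p$ is the line over $k=\overline{\mathbb F_p(x_4,\dots,x_n)}$ punctured at $0,1,\infty,x_4,\dots,x_n$. A local system on it is \emph{arithmetic} if it has a \emph{model}, that is, an extension to a lisse sheaf on $U_T$ for some connected $T$ \'etale and of finite type over $M_{\mathbb F_p}$. Irreducible local systems of geometric origin are arithmetic.

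\begin{question}\label{q}
Is every irreducible tame arithmetic local system on the generic line in characteristic $p$ braid-finite?
\end{question}

The analogue in characteristic zero is immediate. In characteristic $p$ the tame fundamental group of $U_s$ varies with $s$, and the braid group does not act on it. Our first theorem extends the lifting step of Yang and Zuo to all $n$, all primes and all tame local monodromy with a cusp.

\begin{theorem}\label{thm:lift}
Let $U$ be the generic line in characteristic $p$. Let $A/U$ be a tame abelian scheme with real multiplication by $K$ and with at least one cusp. Then there is an $\OO_K$-linear isogeny $A\to A'$ of $p$-power degree with the following property. For every complete discrete valuation ring $R$ of characteristic zero with residue field $k$ containing all conjugates of $\OO_K$, and every lifting $U_R$ of the punctured line, $A'$ lifts to $U_R$ together with its real multiplication. The eigen local systems of $A$ are braid-finite.
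\end{theorem}

Here $p$ may ramify in $K$ and may equal $2$. Through the Langlands correspondence we obtain a statement about individual curves over finite fields.

\begin{theorem}\label{thm:closed}
Fix $n$, $p$ and a number field $K\subset\Qb_\ell$. There is a dense open subset $M^K\subset M_{\mathbb F_p}$ such that the following holds for every point $s$ of $M^K$ with values in a finite field. Every irreducible tame rank-2 local system on $U_s$ with determinant $\Qb_\ell(-1)$, with Frobenius traces in $K$ and with a cusp is braid-finite.
\end{theorem}

For $n=4$ only finitely many cross-ratios $\lambda\in\Fp$ are excluded. The closest earlier result is due to Lam \cite{La1}. He showed that only finitely many $\lambda$ carry a nontrivial local system with unipotent local monodromy pulled back from a given quaternionic Shimura variety, when $p$ is inert in its totally real field. For general local monodromy such finiteness is false, and Theorem~\ref{thm:closed} says that, in the presence of a cusp, algebraic solutions are the only cause.

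\begin{corollary}\label{cor}
An irreducible tame arithmetic rank-2 local system on the generic line in characteristic $p$, with trivial determinant and a cusp, is braid-finite. Its lifts therefore occur in the lists of \cite{LT} and \cite{LLL}.
\end{corollary}

In arbitrary rank we have a positive answer under a condition on the coefficients. Let $\zeta_p$ be a primitive $p$-th root of unity.

\begin{theorem}\label{thm:rank}
Let $\LL$ be an irreducible arithmetic local system of rank $r$ on the generic line in characteristic $p$. Choose a model with determinant of finite order, and let $K$ be a number field containing the coefficients of its Frobenius polynomials. If $[K(\zeta_p):K]>r$, then $\LL$ is tame and braid-finite. This applies in particular when $p>r[K:\Q]+1$.
\end{theorem}

Nevertheless Question~\ref{q} has a negative answer in every characteristic, even for abelian schemes.

\begin{theorem}\label{thm:exotic}
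Let $p$ be a prime. Put $\ell=2$ if $p$ is odd, and $\ell=3$ if $p=2$. On the generic four-punctured line in characteristic $p$ there is a tame abelian scheme whose $\ell$-adic $H^1$ has an irreducible summand that is not braid-finite.
\end{theorem}

Thus the generic line carries motives in characteristic $p$ whose monodromy belongs to no algebraic solution in characteristic zero. One case in rank $2$ is not decided here: local systems with infinite monodromy, no cusp, and $\zeta_p+\zeta_p^{-1}\in K$.

\section{\bf Proof of Theorem~\ref{thm:lift}}

In \cite{YZ} the obstruction to deforming the abelian scheme lies in a sum of copies of $H^1(\PP,\OO(-1))$, for numerical reasons special to the local monodromy. We derive the vanishing from genericity instead. On the generic line there is a bundle of derivations, in both the fibre and the base directions, whose $H^1$ is zero. It suffices to map this bundle nontrivially to each line bundle that carries an obstruction. Over $\mathbb C$, isomonodromy was used to constrain Hodge filtrations by Landesman--Litt \cite{LaLi}. In characteristic $p$ the required maps exist only after an isogeny.

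\subsection{\bf Classifying maps to splitting models.}
Fix a power $N\geq4$ of $\ell$ and put $G=\SL(\OO_K/N)$. Let $\OO$ be the ring of integers of the field generated over $W(\Fp)[1/p]$ by the conjugates of $K$. Let $\HH$ be the Pappas--Rapoport splitting model over $\OO$ of the Hilbert modular variety with symplectic level $N$ structure. We include one polarization module from each narrow ideal class. Choose a smooth projective $G$-equivariant toroidal compactification $\overline\HH$, and let $\Theta$ be the logarithmic tangent bundle of its special fibre.

For a homomorphism $\tau\colon\OO_K\to\Fp$, let $e_\tau$ be the ramification index of its kernel. The generalized $\tau$-eigenspace of the Hodge bundle has a universal filtration with invertible quotients $\omega_{\tau,1},\dots,\omega_{\tau,e_\tau}$, of which $\omega_{\tau,1}$ is the subbundle. We use the following facts; see \cite[Theorem 2.9 and \S\S2--3]{RX}, and \cite{Ra} near the boundary. All the maps are $G$-equivariant.
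\begin{itemize}
\item[(H1)] $\overline\HH$ is smooth over $\OO$, with relative normal crossings boundary. The bundle $\Theta$ has a filtration whose quotients are the line bundles $\mathcal N_{\tau,j}=\omega_{\tau,j}^{-2}$.
\item[(H2)] The map recording the deformation of $\omega_{\tau,1}$ is a surjection $\Theta\to\mathcal N_{\tau,1}$. On the ordinary locus the Kodaira--Spencer isomorphism makes $\Theta$ an invertible module over $\OO_K\otimes\OO_{\HH_{\Fp}}$, and $\mathcal N_{\tau,1}$ is its largest quotient on which $\OO_K$ acts by $\tau$.
\item[(H3)] Multiplication by a uniformizer gives maps $\omega_{\tau,j}\to\omega_{\tau,j-1}$, and hence maps $\mathcal N_{\tau,j-1}\to\mathcal N_{\tau,j}$. They are isomorphisms on the ordinary locus.
\end{itemize}

Let $\kappa$ be the separable closure of a finitely generated extension of $\mathbb F_p$, with the punctures rational over $\kappa$. Let $A/U_\kappa$ be tame, with real multiplication by $K$ and with a cusp. The cusp forces the generic fibre of $A$ to be ordinary. Its Lie algebra is then free over $\OO_K\otimes\kappa(x)$, so $A$ has a polarization of the required kind \cite[\S1]{Ra}. The filtration of its Hodge bundle is unique at the generic point.

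Let $\varpi\colon Y\to\PP_\kappa$ be the tame, possibly disconnected, $G$-cover of level structures. By properness we get an equivariant map
\[f\colon Y\longrightarrow\overline\HH_{\Fp}.\]
It is a logarithmic morphism when $Y$ is marked by $\varpi^{-1}(D)$. For an equivariant vector bundle $\mathcal F$ on $Y$ put $\mathcal F^\flat=(\varpi_*\mathcal F)^G$. This functor preserves ranks, and it is exact because the stabilizers have order prime to $p$.

Let $\mathcal T$ be the sheaf of $\mathbb F_p$-derivations of $\OO_{\PP_\kappa}$ that preserve the ideal of $D$. It is an extension
\begin{equation}\label{eq:T}
0\to T_{\PP}(-D)\to\mathcal T\to\operatorname{Der}(\kappa)\otimes_\kappa\OO_{\PP}\to0.
\end{equation}
These derivations lift uniquely to logarithmic derivations on $Y$, since $\varpi$ is tame. Thus $df$ gives a map $\mathcal T\to(f^*\Theta)^\flat$.

\subsection{\bf Choosing the abelian scheme in its isogeny class via the Tate parameter.}
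The next lemma is a form of Frobenius untwisting, as used in \cite{KYZ} and \cite{La2} when $p$ is unramified. Working at a cusp lets us treat all $\tau$ at once and allow ramification.

\begin{lemma}\label{lem:untwist}
After replacing $A$ by an $\OO_K$-linearly isogenous abelian scheme over $U_\kappa$, through an isogeny of $p$-power degree, there is a nonzero map $\mathcal T\to(f^*\mathcal N_{\tau,j})^\flat$ for every $\tau$ and $j$.
\end{lemma}

\begin{proof}
Choose a tame extension $E=\kappa(\!(s)\!)$ of the completion of $\kappa(x)$ at a cusp, over which $A[N]$ is constant. Then $A_E$ has split multiplicative reduction. Its uniformization is described by an invertible $\OO_K$-module $\mathfrak n$ and a parameter $\mathbf q\in E^\times\otimes_{\mathbb Z}\mathfrak n$ with $\operatorname{ord}(\mathbf q)\neq0$. Its Kodaira--Spencer class is $d\log\mathbf q\in\Omega^1_{E/\mathbb F_p}\otimes\mathfrak n$; see \cite[\S1.1]{Ka}. Among the abelian schemes allowed in the lemma, choose one for which the integral ideal $\mathfrak w=\operatorname{ord}(\mathbf q)\mathfrak n^{-1}$ has least norm.

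Let $\mathfrak p$ be a prime of $K$ above $p$, and suppose $\mathbf q\in\mathfrak p(E^\times\otimes\mathfrak n)$. Then the connected-\'etale sequence of $A[\mathfrak p]$ splits over $E$. The extension $E/\kappa(x)$ is separable, so forming the reduced subscheme of $A[\mathfrak p]$ commutes with it. Hence the sequence already splits over $\kappa(x)$. The quotient of $A$ by the resulting \'etale subgroup extends to an abelian scheme over $U_\kappa$. Its period lattice is $\mathfrak p^{-1}$ times that of $A$, so its ideal is $\mathfrak p^{-1}\mathfrak w$. This contradicts minimality.

Since $d\log$ is injective on $E^\times/E^{\times p}$, it follows that $d\log\mathbf q$ is nonzero in $\Omega^1_E\otimes\mathfrak n/\mathfrak p\mathfrak n$. Identify $\mathfrak n/\mathfrak p\mathfrak n$ with $\OO_K/\mathfrak p$, and write $\mathbf q\equiv\sum q_i\otimes b_i$. The components of $d\log\mathbf q$ are the forms $\sum\tau(b_i)\,d\log q_i$, for the $\tau$ with kernel $\mathfrak p$. The Cartier operator permutes them cyclically, so all are nonzero.

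Finally $\Omega^1_E=\Omega^1_{\kappa(x)}\otimes E$, as the two fields have a common $p$-basis. By (H2), each composite $\mathcal T\to(f^*\Theta)^\flat\to(f^*\mathcal N_{\tau,1})^\flat$ is nonzero. Now apply (H3).
\end{proof}

\subsection{\bf Lifting the classifying map by logarithmic deformation theory.}
Let $U$ be the generic line, and let $\kappa\subset k$ be the separable closure of $\mathbb F_p(x_4,\dots,x_n)$. For large $m$, the pullback of $A$ by the $m$-th power of the absolute Frobenius of $U$ is defined over $U_\kappa$, and it is isogenous to $A$. Let $A'$ be the abelian scheme obtained from it by Lemma~\ref{lem:untwist}, with classifying map $f$.

The coboundary of \eqref{eq:T} is the Kodaira--Spencer map of the punctured line. It is an isomorphism for our choice of $\kappa$, so $H^1(\PP,\mathcal T)=0$. A nonzero map to a line bundle on a curve has torsion cokernel and is therefore surjective on $H^1$. Thus each $(f^*\mathcal N_{\tau,j})^\flat$ has vanishing $H^1$, and (H1) gives
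\begin{equation}\label{eq:van}
H^1\big(\PP,(f^*\Theta)^\flat\big)=0.
\end{equation}

Extend scalars to $k$ and fix $U_R$. The tame cover $Y$ lifts uniquely to a $G$-cover $Y_R$. By logarithmic smoothness \cite[\S3]{Kato}, the liftings of the logarithmic morphism $f$ from one infinitesimal neighbourhood to the next form a torsor under $f^*\Theta$. By tameness, equivariant liftings exist locally on $\PP$ and form a torsor under $(f^*\Theta)^\flat$. This torsor is trivial by \eqref{eq:van}.

The resulting formal morphism algebraizes to $Y_R\to\overline\HH$. It is logarithmic at every finite level, so the inverse image of the boundary lies over the punctures. The pullback of the universal polarized abelian scheme descends under $G$ to the desired lifting of $A'$ over $U_R$.

The lifts of $x_4,\dots,x_n$ are algebraically independent over $\Q$, because their reductions are so over $\mathbb F_p$. The generic fibre of the lifted abelian scheme is therefore defined over a finitely generated extension of $\Qb(M)$. Its eigen local systems are fixed by an open subgroup of $\pi_1(M_{\Qb})$, and they are lifts of those of $A$. \qed

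\section{\bf Proof of Theorem~\ref{thm:closed} and Corollary~\ref{cor}}

Let $\LL$ be as in Theorem~\ref{thm:closed}. Its trace field is totally real by purity, and it is one of the finitely many subfields of $K$. So we may assume it is $K$. By Drinfeld's theorem, in the form \cite[Theorem 2.1]{KP}, $\LL$ is an eigen local system of an abelian scheme $A/U_s$ with real multiplication by $K$ and with a cusp. Tameness is shared by the members of a compatible system on a curve \cite[Th\'eor\`eme 9.8]{De1}, so $A$ is tame.

Apply Lemma~\ref{lem:untwist} with $\kappa=\Fp$. Now $\mathcal T=T_{\PP}(-D)$ has degree $2-n$, so
\[2\deg f^*\omega_{\tau,j}\leq(n-2)|G|\qquad\text{for all }\tau,j.\]
The determinant of the Hodge bundle thus has degree on $Y$ bounded independently of $s$ and $\LL$. A power of this determinant is ample on the minimal compactification $\HH^*$ of the Deligne--Pappas model \cite{Ch,DP}.

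We now use a space of maps, as in \cite{La2}. The tame $G$-covers of $n$-pointed lines form a bounded family. Consider such a cover together with an equivariant map to $\HH^*$ satisfying the degree bound, for which the inverse image of the boundary is nonempty and lies over the punctures. These data are parametrized by a scheme $T$ of finite type over $M_{\Fp}$. After stratifying $T$, we have over $U_T$ a tame family of abelian schemes with real multiplication by $K$ and with a cusp. Up to isogeny it contains all the $A$ above.

Remove from $M_{\Fp}$ the closures of the images of the non-dominant irreducible components of $T$, together with their Galois conjugates. The complement defines $M^K$. A dominant component has a $k$-point above the generic point of $M_{\Fp}$, and there the eigen local systems are braid-finite by Theorem~\ref{thm:lift}. They are then braid-finite along the whole component. This proves Theorem~\ref{thm:closed}.

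For the corollary, choose a model of the local system over $U_T$. Its determinant comes from $T$. By class field theory it becomes $\Qb_\ell(-1)$ after a finite \'etale cover of $T$ and a constant twist. By Deligne's theorem \cite{De2}, the Frobenius traces then lie in a number field $K$. Apply Theorem~\ref{thm:closed} at a closed point of $T$ above $M^K$. The fibre there has a lift in common with the generic fibre, so it is irreducible, has a cusp, and is braid-finite exactly when the generic fibre is. \qed

\section{\bf Proof of Theorem~\ref{thm:rank}}

\subsection{\bf Tameness on the total space via a companion.}
By Chebotarev's theorem there is a finite place $v\nmid p$ of $K$ that is inert in $K(\zeta_p)$. By \cite[Theorem 1.1]{Dr}, the model of $\LL$ on $U_T$ has a $v$-adic companion $\LL'$. The characteristic polynomials of all elements of its monodromy group have coefficients in $K_v$. An element of order $p$ would have an eigenvalue of degree $[K(\zeta_p):K]>r$ over $K_v$, which is impossible.

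Wild inertia groups act through finite $p$-groups, so $\LL'$ is tame on every curve mapping to $U_T$. By \cite[Th\'eor\`eme 9.8]{De1} the same holds for $\LL$. By \cite[Theorem 4.4]{KS}, any pullback of $\LL$ to a smooth variety is therefore tame along every divisor at infinity.

\subsection{\bf Lifting a surface to characteristic zero.}
Extend scalars to $\Fp$, and shrink $T$ so that it is finite \'etale over an open subset $M'\subset M_{\Fp}$. Put $W=W(\Fp)$. Choose a smooth complete intersection curve $B\subset\overline M_{0,n}$ over $W$, transverse to the boundary $\partial$, whose special fibre meets $M'$.

Let $C^0$ be a component of the inverse image of $B_{\Fp}$ in $T$. Let $C$ be its smooth compactification and put $\Sigma=C\setminus C^0$. We get a separable logarithmic morphism $\phi\colon(C,\Sigma)\to(B_{\Fp},\partial)$.

Given a lifting of $(C,\Sigma)$ to the next order, the obstruction to lifting $\phi$ lies in $H^1(C,\phi^*T_B(-\partial))$. Changing the lifting of $(C,\Sigma)$ changes this obstruction through the map
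\[H^1(C,T_C(-\Sigma))\longrightarrow H^1(C,\phi^*T_B(-\partial)),\]
which is onto because $d\phi\neq0$. So $(C,\Sigma,\phi)$ lifts formally to $W$, and hence algebraically.

Pull the universal stable curve back to $C_W$. Its singularities have the form $xy=s^e$, where $s$ defines a section of $\Sigma_W$. Resolving them gives a smooth projective surface over $W$ in which $U_{C^0_W}$ is the complement of a relative normal crossings divisor. On the special fibre $\LL$ is tame along this divisor, so it extends to $U_{C^0_W}$; see \cite[XIII]{SGA} and \cite[Appendix A]{LO}.

It follows that a lift of a fibre of $\LL$ is fixed by the geometric fundamental group of $C^0_W$ in characteristic zero. By the Lefschetz theorem, this group has open image in $\pi_1(M_{\Qb})$. That fibre is thus braid-finite, and so is $\LL$. \qed

\section{\bf Proof of Theorem~\ref{thm:exotic}}

The action of $\PGL(\Fq)$ on $\PP$ does not lift to characteristic zero for large $q$. We construct a tame cover of a line with a moving puncture that maps equivariantly to this $\PP$, and we pull back an elliptic curve. A finite braid orbit would force the action to lift.

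Fix a power $q\geq7$ of $p$, and take it to be a power of $4$ if $p=2$. Let $\kappa\subset k$ be the separable and algebraic closures of $\Fp(t)$. We write $G_P$ for the absolute Galois group of a field $P$.

\subsection{\bf Constructing a tame cover from an additive polynomial.}
Put $x_0=t$, let $x_1,\dots,x_q$ be the $(q+1)$-th roots of unity other than $1$, and put $\delta(x)=\prod_{i=0}^q(x-x_i)$. A prime denotes $\partial/\partial x$.

\begin{lemma}\label{lem:g}
There are $y_0,\dots,y_q\in\kappa^\times$ and $g\in\kappa[x]$ of degree at most $q$ such that
\[g(x_i)=y_i^q,\qquad y_i\,g'(x_i)=\delta'(x_i)\qquad(0\leq i\leq q).\]
Moreover $\partial_tg=c\prod_{i\geq1}(x-x_i)$ for some $c\in\kappa^\times$.
\end{lemma}

\begin{proof}
Define $g$ from the $y_i^q$ by interpolation. The remaining $q+1$ equations in the $y_i$ have Jacobian matrix $\operatorname{diag}(g'(x_i))$. It is invertible at every solution, since $\delta'(x_i)\neq0$. The solutions therefore form an \'etale scheme over the $t$-line minus $\{x_1,\dots,x_q\}$.

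This scheme is nonempty: at $t=1$ we have $\delta=x^{q+1}-1$, and $y_i=x_i^{-1}$, $g=x$ is a solution. So it has a $\kappa$-point over the generic point. Differentiating $g(x_i)=y_i^q$ in $t$ gives $(\partial_tg)(x_i)=0$ for $i\geq1$, and $(\partial_tg)(x_0)=-g'(x_0)\neq0$.
\end{proof}

Consider the equation
\begin{equation}\label{eq:add}
z^{q^2}-g(x)z^q+\delta(x)z=0.
\end{equation}
Equations of this shape are familiar from Drinfeld modules and from Abhyankar's projective polynomials \cite{Ab}; the conditions of Lemma~\ref{lem:g} are designed to make this one tame. Its roots form a two-dimensional $\Fq$-vector space. Choose a basis $z_1,z_2$ and put $u=z_1/z_2$. The extension $\kappa(x,u)/\kappa(x)$ is Galois, and its group is a subgroup $H\subset\PGL(\Fq)$ acting on $u$ by M\"obius transformations. Let $Y\to\PP_\kappa$ be the corresponding cover.

\begin{proposition}\label{prop:Y}
\begin{enumerate}
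\item The cover $Y\to\PP$ is tame, and it is \'etale away from the $x_i$.
\item The points above the $x_i$ are exactly the points where $u\in\PP(\Fq)$. At such a point $u$ is unramified, and the inertia group is a split torus of order $q-1$ fixing the value of $u$.
\item The field $\Fp(u)$ is algebraically closed in $k(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $s=x-x_i$. For $y=z^{q-1}\neq0$, equation \eqref{eq:add} reads
\[y^{q+1}-gy+\delta=0,\qquad\text{that is,}\qquad y=\delta/(g-y^q).\]
For $y\in y_i+s\kappa[[s]]$ we have $g-y^q=g'(x_i)s+O(s^2)$. By Lemma~\ref{lem:g}, the map $y\mapsto\delta/(g-y^q)$ preserves $y_i+s\kappa[[s]]$. It takes two series whose difference has order $m\geq1$ to two whose difference has order $qm-1>m$. So it has a fixed point, which gives a root $a\in\kappa[[s]]^\times$ of \eqref{eq:add}.

Since $g(x_i)\neq0$, Hensel's lemma gives another solution $y$, of order one in $s$. A $(q-1)$-th root $b$ of it is a root of \eqref{eq:add} independent of $a$. The local splitting field is thus $\kappa(\!(s^{1/(q-1)})\!)$, with uniformizer $b/a$. Inertia fixes $a$ and multiplies $b$ by $\Fq^\times$. This gives the assertions above the $x_i$.

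At a finite point with $\delta\neq0$, equation \eqref{eq:add} is \'etale and its nonzero roots are units. The element $\mu=z_1^qz_2-z_1z_2^q$ satisfies $\mu^{q-1}=\delta$, so it is a unit and $u\notin\PP(\Fq)$. We take differentials over $\Fp$, so that $dt$ is included. From $\delta\,dz=z^q\,dg-z\,d\delta$ we obtain
\begin{equation}\label{eq:du}
du=\frac{\mu}{\delta z_2^2}\,\big(g'\,dx+\partial_tg\,dt\big).
\end{equation}
This does not vanish, by Lemma~\ref{lem:g}.

At $x=\infty$, divide the roots by $x^{1/(q-1)}$. This leaves $u$ unchanged and replaces $(g,\delta)$ by $(g/x^q,\delta/x^{q+1})$. The same reasoning applies, since $\partial_tg/x^q$ takes the value $c\neq0$. This proves (1) and (2), and it shows that $u\colon Y\to\PP_{\Fp}$ has nowhere vanishing differential.

By (2), $k(Y)/k(u)$ is separable. So a finite extension of $\Fp(u)$ inside $k(Y)$ is separable and lies in $\kappa(Y)$. It gives a factorization $Y\to Z\to\PP_{\Fp}$ through a smooth projective curve over $\Fp$. Since the differential of $u$ never vanishes, $Z\to\PP$ is \'etale and hence an isomorphism.
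\end{proof}

By (2) we may choose the basis $z_1,z_2$ so that $H$ contains the torus $T_0=\{u\mapsto au:a\in\Fq^\times\}$.

\subsection{\bf The function $u$ does not lift.}
Let $F$ be an algebraic closure of $\Qb(t)$. Fix a place of $\Qb$ above $p$ and extend its Gauss valuation to $F$. The residue field is $k$. Lift the points $x_i$ to $t$ and to the roots of unity in $F$. Being tame, $Y$ lifts with its $H$-action to a smooth curve $\mathcal Y$ over the valuation ring of $F$. For $a\in\PP(\Fq)$ the reduced divisor $u^{-1}(a)$ lifts to a union $D_a$ of ramification sections. The group $H$ permutes the $D_a$ as it permutes $\PP(\Fq)$.

\begin{lemma}\label{lem:nolift}
There is no $w\in F(Y)$ whose fibres over $0,1,\infty$ are $\nu D_0,\nu D_1,\nu D_\infty$ for an integer $\nu\geq1$.
\end{lemma}

\begin{proof}
For $h\in T_0$ the functions $w\circ h$ and $w$ have the same divisor, so they are proportional. Hence every $\nu D_a$ is a fibre of $w$. For any $h\in H$ the divisor of $w\circ h$ is then a difference of two fibres of $w$, so $w\circ h$ is a M\"obius transform of $w$.

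This embeds $H$ in $\PGL(F)$, because $H$ acts faithfully on the set of the $D_a$. A finite subgroup of $\PGL(F)$ with an element of order $q-1\geq6$ is cyclic or dihedral, and it has only one cyclic subgroup of that order. But $H$ has two: $T_0$ and a split torus fixing $1$.
\end{proof}

\subsection{\bf A finite orbit would produce a lifting.}
Let $\mathcal E$ be the Legendre elliptic curve if $p$ is odd, and the Hesse curve if $p=2$. It has full level $\ell$ structure and is smooth over the complement of a set $S$ of three or four cusps in $\PP$. Identify this $\PP$ with the $u$-line so that $\{0,1,\infty\}\subset S\subset\PP(\Fq)$.

The projective geometric $\ell$-adic monodromy group $\Pi$ of $\mathcal E$ is an open pro-$\ell$ subgroup of $\PGL(\mathbb Z_\ell)$, trivial modulo $\ell$. The inertia groups at distinct points of $S$ are unipotent, and their fixed lines are distinct modulo $\ell$. So no two of them have $\Pi$-conjugate open subgroups.

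Let $\mathbb V$ be the $\ell$-adic $H^1$ of $u^*\mathcal E$ on $Y^0=Y\setminus u^{-1}\PP(\Fq)$, and let $\rho$ be its projectivization. We use the same letters for their lifts to $Y^0_F$. By Proposition~\ref{prop:Y}(3), $\rho$ has image $\Pi$. Write $\Pi=\varprojlim\Pi_m$ with $\Pi_m$ finite. The corresponding covers $Y_m\to Y_F$ have good reduction.

We use two elementary facts.
\begin{itemize}
\item[(A)] Two homomorphisms to $\PGL(\Qb_\ell)$ are equal if they agree on a normal subgroup whose image is Zariski dense. This holds because that image has trivial centralizer.
\item[(B)] Let $P$ be finitely generated over an algebraically closed field, and let $P_1,P_2\subset P$ be function fields of curves. If a representation of $G_P$ with infinite image factors through both $G_{P_1}$ and $G_{P_2}$, then $P_1$ and $P_2$ are algebraically dependent. Otherwise $G_P$ would have open image in $G_{P_1}\times G_{P_2}$, and the representation would have finite image.
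\end{itemize}
We also use the theorem of Corlette--Simpson \cite{CS}, with its hypothesis at infinity removed by Loray--Pereira--Touzet \cite{LPT}. It says that a Zariski dense $\SL(\mathbb C)$-local system on a smooth quasi-projective variety is, projectively, of one of two kinds. Either it is pulled back from an orbicurve, or it is an eigen local system of an abelian scheme with multiplication by a CM field, all of whose eigen local systems have rank $2$. This theorem was applied to finite braid orbits in \cite{LLL}.

\begin{proposition}\label{prop:inf}
Let $F_1\subset F$ be a finite extension of $\Qb(t)$ over which $Y^0_F$ is defined. The isomorphism class of $\mathbb V$ on $Y^0_F$ has infinite orbit under $\operatorname{Gal}(F/F_1)$.
\end{proposition}

\begin{proof}
Suppose the orbit is finite. After enlarging $F_1$, we can spread $Y^0_F$ out to a smooth surface $\mathcal S$ over $\Qb$, fibred over a curve with function field $F_1$, such that $\rho$ extends to $\pi_1(\mathcal S)$. The image of the extension is compact and normalizes $\Pi$, so it lies in $\PGL(\Q_\ell)$ and contains $\Pi$ with finite index. Enlarging $F_1$ again, we may assume it is $\Pi$. Put $L=\Qb(\mathcal S)$.

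\smallskip
{\bf Step 1. Over a finite extension of $L$, $\rho$ comes from a curve.}
For large $m$ the kernel of $\Pi\to\Pi_m$ lifts to $\SL(\mathbb Z_\ell)$. Apply the theorem just recalled on the corresponding cover $\mathcal S_m$. By spreading out and specializing, the data in either case may be taken over $\Qb$. Only the second case needs an argument.

So let $\mathcal A/\mathcal S_m$ have multiplication by a CM field $\Phi$. Denote its eigen local systems by $\mathbb V_\sigma$ and their projectivizations by $\rho_\sigma$, with $\rho_{\sigma_0}=\rho$. Descend $\mathcal A$ to a sufficiently large finitely generated field $\Lambda\subset F(Y_m)$. The special fibre of $Y_m$ defines a discrete valuation $v$ on $\Lambda$. Let $\Gamma_v$ be a decomposition group.

Both $\rho_{\sigma_0}$ and the projective representation of $u^*\mathcal E$ over the residue field are representations of $\Gamma_v$. They agree on the normal subgroup $\Gamma_v\cap G_{F(Y_m)}$, so they are equal by (A). In particular, inertia acts on $\mathbb V_{\sigma_0}$ by scalars. Thus $\mathcal A$ has potentially good reduction at $v$. Indeed $\Phi$ acts on the rational character group of the toric part, so a nonzero toric part would give nontrivial unipotent inertia on every $\mathbb V_\sigma$.

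Inertia elements at $v$, and Frobenius elements at closed points of a model of the reduction, act through $\Phi$-linear endomorphisms of abelian varieties. For such an element the values of $\operatorname{tr}^2/\det$ on the $\mathbb V_\sigma$ are the conjugates of one element of $\Phi$. The value at $\sigma_0$ is rational, since it is computed from $u^*\mathcal E$. So the values do not depend on $\sigma$.

For inertia elements, which act with finite order, the common value is $4$. Hence every $\rho_\sigma$ is unramified at $v$. By Chebotarev's theorem and (A), the $\rho_\sigma$ are conjugate to one another on $\Gamma_v$. By purity they extend over the smooth model of $Y_m^0$, where they are determined by their restrictions to the special fibre \cite[XIII]{SGA}. So they are conjugate on $\pi_1(Y^0_m)$, and by (A) on $\pi_1(\mathcal S_m)$.

An irreducible local system underlies at most one complex variation of Hodge structure, up to a shift. Applying this to the adjoint local systems, we see that all coordinates of the period map of $\mathcal A$ have the same fibres. Thus $\mathcal A$ has one modulus, and after adding a level structure it is pulled back from a curve. This completes Step~1.

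\smallskip
{\bf Step 2. Over $L$ itself, $\rho$ comes from a curve.}
Let $L'/L$ be finite Galois, and suppose $\rho|_{G_{L'}}$ factors through $G_{P'}$, where $P'\subset L'$ is the function field of a curve. We may take $P'$ algebraically closed in $L'$. By (B) it is then unique, and so it is stable under $\operatorname{Gal}(L'/L)$.

Let $L'_\infty/L'$ and $P'_\infty/P'$ be the extensions cut out by $\rho$. Then $P'_\infty$ is the algebraic closure of $P'$ in $L'_\infty$. The group $\operatorname{Gal}(L'_\infty/L)$ acts on $P'_\infty$ with finite kernel. This kernel is killed by $\rho$, since $\Pi$ has no nontrivial finite normal subgroup. The fixed field of the action is the function field of a smooth projective curve $C/\Qb$. It lies in $L$, and $\rho$ factors through its Galois group.

\smallskip
{\bf Step 3. Reducing the curve modulo $p$.}
We now have $\Pi_m$-covers $C_m\to C$ and finite equivariant maps $Y_m\to C_{m,F}$. For large $m$ the genus of $C_m$ is at least $2$, because $\Pi$ is not virtually abelian. Since $Y_m$ has good reduction, so does $C_m$, and the map extends to a finite map of smooth models \cite[Corollary 4.10]{LiLo}.

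The group $\Pi_m$ has order prime to $p$ and acts faithfully on the special fibre of the model of $C_m$. Taking quotients gives a smooth model $\mathcal C$ of $C$ and a finite map $h\colon\mathcal Y\to\mathcal C$. Distinct branch points of $C_m\to C$ have distinct reductions. The special fibre $\overline C$ is defined over $\Fp$, and it carries a $\Pi$-tower that pulls back to the tower of $\rho$ on $Y_k$.

Thus in characteristic $p$ the representation $\rho$ comes both from $\overline C$ and from the $u$-line. By (A) the two resulting representations agree already over a finitely generated subfield of $k(Y)$. By (B) and Proposition~\ref{prop:Y}(3), the reduction of $h$ is $\psi\circ u$ for some $\psi\colon\PP\to\overline C$. By the same proposition, $\psi$ pulls the tower on $\overline C$ back to that of $\mathcal E$.

It follows that $S$ is the inverse image under $\psi$ of the set of points with infinite inertia. The map $\psi$ is injective on $S$, since inertia groups at distinct points of $S$ have no conjugate open subgroups. So $\psi$ has three fibres consisting of a single point. If $e$ is its separable degree, the Riemann--Hurwitz formula gives $2e-2\geq3(e-1)$. Hence $\psi$ is purely inseparable, say of degree $\nu$, and $C\simeq\PP$.

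Let $a\in\{0,1,\infty\}$. The points of $D_a$ have infinite inertia, so $h$ sends them to branch points of the tower. These all reduce to $\psi(a)$, and so they are a single point $c_a$. Conversely, a point above $c_a$ has infinite inertia, so it lies in some $D_b$ with $\psi(b)=\psi(a)$, that is, in $D_a$. Comparing with the special fibre gives $h^*(c_a)=\nu D_a$. A coordinate on $C$ taking $c_0,c_1,c_\infty$ to $0,1,\infty$ now contradicts Lemma~\ref{lem:nolift}.
\end{proof}

\subsection{\bf Passing to four punctures.}
Put $\lambda=t^{q+1}$, so that $U=\PP_k\setminus\{0,1,\lambda,\infty\}$ is the generic four-punctured line. The tame map $x\mapsto x^{q+1}$ sends $x_0$ to $\lambda$ and the other $x_i$ to $1$. Its composite with $Y\to\PP$ restricts to a tame finite \'etale cover $Y'\to U$.

Let $A/U$ be the Weil restriction of $u^*\mathcal E$ along this cover. Its $\ell$-adic $H^1$ is the direct image of $\mathbb V$, which is tame and semisimple. Suppose all its irreducible summands were braid-finite. Then its lift to $U_F$ would be fixed by an open subgroup of $\operatorname{Gal}(F/\Qb(t))$. The same would hold for the pullback of that lift to $Y'_F$, and hence for the irreducible summand $\mathbb V$ of this pullback. This contradicts Proposition~\ref{prop:inf}. \qed

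\end{document}
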